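\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\EG}{\underline{E}\Gamma}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Pos}{Pos}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{An isomorphism theorem for positive scalar curvature and the
reduction to finite groups}
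\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Existence and concordance classification of metrics with $\scal>0$ on closed
manifolds of dimension $\ge5$ with fundamental group $\Gamma$ are governed by
Stolz's groups $R_n(\Gamma)$. We prove the analog of the Farrell-Jones and
Baum-Connes conjectures for these groups, for every countable group $\Gamma$
and without a spin or orientability assumption.

After stabilization with Euclidean factors, $R_n(\Gamma)$ is for all $n$ an
equivariant homology group of the classifying space for proper actions, with
coefficients the corresponding groups of the finite subgroups. For torsion
free $\Gamma$ it is a generalized homology group of $B\Gamma$. Without
stabilization we obtain the isomorphism in all degrees, and the
Mayer-Vietoris sequence in degrees $n\le7$.

As an application we reduce the concordance classification on spin
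$5$-manifolds with torsion free acyclic fundamental group to that on $S^5$.

MSC-number: 53C21, 57R90
\end{abstract}

\section{Introduction}
We investigate how the metrics of positive scalar curvature on a closed smooth
manifold $M^n$ depend on its fundamental group $\Gamma$. For $n\ge5$, surgery
turns this into a bordism problem. Stolz \cite{St98,St22} introduced the
bordism group $R_n(\Gamma)$ of compact $n$-manifolds whose boundary carries a
metric with $\scal>0$. (The normal structure, suppressed in the notation, is
the one determined by $M$.) He proved that $M$ admits such a metric if and
only if $[M]=0\in R_n(\Gamma)$, and that in this case $R_{n+1}(\Gamma)$ acts
freely and transitively on the concordance classes.

For spin manifolds, the usual way to study these groups is the index map to
$KO_n(C^*_{red}\Gamma)$. The Gromov-Lawson-Rosenberg conjecture predicted that
it detects $[M]$, and the Baum-Connes conjecture predicted that its target is
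an equivariant homology group of $\EG$, the classifying space for proper
actions. Neither prediction is correct. Schick \cite{Sch} disproved the first.
Joachim and Schick \cite{JS} confirmed it for groups of small dimension with
injective assembly map, but showed that even the class in $KO_n(B\Gamma)$ does
not decide the question in general, and that the twisted version fails too.
Counterexamples to the second are given in \cite{OA3}.

On the other hand, recent obstructions hold for all groups. By \cite{OA1},
manifolds with $\scal>0$ are rationally inessential. By Ma, Wang, Xie, Yu and
Zhu \cite{MWXYZ}, in the spin case their Dirac class vanishes in
$KO_n^\Gamma(\EG)$, which settles existence after multiplication with Bott
manifolds. These theorems concern invariants of $[M]$. They do not describe
the groups $R_n(\Gamma)$, and they do not detect the example of \cite{JS}.

We show that the formula which was expected for $KO_*(C^*_{red}\Gamma)$ holds
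for the geometric groups themselves. As in $L$-theory, the statement is
cleanest for a stabilized version $R^{st}_n(\Gamma)$, in which a manifold is
identified with its product with a large Euclidean cube.

More precisely: we construct a $\Gamma$-homology theory $\cR^{st}_*$ with
$\cR^{st}_*(\Gamma/H)=R^{st}_*(H)$ and prove that the assembly map
\[ \cR^{st}_n(\EG)\longrightarrow R^{st}_n(\Gamma) \]
is bijective for all $n$ and all countable $\Gamma$. The stable existence and
classification problems are therefore assembled from those for the finite
subgroups. The unstabilized assembly map to $R_n(\Gamma)$ is bijective in all
degrees as well. For its source we prove the Mayer-Vietoris property only for
$n\le7$, because there we use smooth minimizing hypersurfaces. We do not
compute the groups $R_*(H)$ for finite $H$.

The first part of the paper constructs the homology theory. Its pattern comes
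from controlled topology \cite{Qu,Ra}, and the form of the statement from
\cite{FJ,DL}. The second part shows that every metric can be made controlled
over $\EG$. It uses graph deformations, which go back to Schoen and Yau
\cite{SY}. The idea of iterating them and summing the decreases of the inverse
metric is due to \cite{OA1}. The closest predecessor of our iteration is
\cite{OA2}. There the coordinates of a map to $\ell^2(\Gamma)$ are treated one
at a time to gain energy, and a term like the last one in \eqref{Y} completes
a square. These deformations produce families of metrics on the covering,
parametrized by an auxiliary manifold or probability space. To get bordisms we
need a path of metrics on the manifold itself. We obtain it from many small
local steps, arranged so that their cutoff errors cancel.

\section{The isomorphism theorem for arbitrary groups}\label{sec_thm}
Fix a connected CW-complex $B$ with a map to $BO$ and with countable
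fundamental group $\Gamma$. Cycles and bordisms carry normal $B$-structures,
and $\widetilde M\to M$ is the $\Gamma$-covering pulled back from $B$. For
$H\subset\Gamma$ let $R_n(H)$ be Stolz's group for the structure
$\widetilde B/H$, and $\Pos_n(H)$ the bordism group of closed such manifolds
with a metric with $\scal>0$. The spin case is $B=BSpin\times B\Gamma$. The
twisted and non-orientable cases of \cite{St98,JS} are included.

For a metric $g$ and a $1$-form $\omega$, not necessarily closed, put
\[ P(g,\omega)=\scal_g-2\dv\omega-|\omega|^2,\qquad
   \delta Y=\dv Y+\omega(Y). \]
For exact $\omega$ this is Perelman's weighted scalar curvature \cite{Pe}.

A \emph{$\Gamma$-complex} is a simplicial complex with a simplicial
$\Gamma$-action. It is \emph{cofinite} if it has finitely many orbits of
simplices. Our model for $\EG$ is the complex of all finite subsets of
$\Gamma$.

\begin{definition}
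Let $X$ be cofinite. An \emph{$\eps$-cycle} of type $(n,k)$ over $X$ consists
of an $(n+k)$-manifold $M$, a proper smooth map $z:M\to(-1,1)^k$, an
equivariant map $F:\widetilde M\to X$, and a pair $(g,\omega)$ on $M$. We
require that $P(g,\omega)\ge1/\eps$, and that the coordinates of $z$ and the
barycentric coordinates of $F$ are $\eps$-Lipschitz. We define
$\eps$-bordisms in the same way, with all data products near the boundary. The
bordism group is $\cP_n^{k,\eps}(X)$.

Likewise $\cR_n^{k,\eps}(X)$ is the bordism group of triples $(M^{n+k},z,F)$
with boundary, where only the boundary carries a pair $(g,\omega)$ and is an
$\eps$-cycle. Put
\[ \cR^k_n(X)=\varprojlim_{\eps\to0}\cR_n^{k,\eps}(X),\qquad
   \cR^{st}_n(X)=\varinjlim_{k\to\infty}\cR_n^k(X),\qquad
   R_n^{st}(\Gamma)=\cR_n^{st}(pt), \]
and similarly for $\cP$. Stabilization is the product with
$(-1/\eps,1/\eps)$, with $z_{k+1}=\eps t$. For general $X$ we take the colimit
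over the cofinite subcomplexes.
\end{definition}

\begin{theorem}\label{main}\
\begin{itemize}
\item[{\rm(1)}] $\cR^{st}_*$ is a $\Gamma$-homology theory, and
$\cR^{st}_*(\Gamma/H)=R^{st}_*(H)$.
\item[{\rm(2)}] $\cR^0_*$ is $\Gamma$-homotopy invariant, and
$\cR^0_*(\Gamma/H)=R_*(H)$. For $X=X_-\cup X_+$ and $Y=X_-\cap X_+$ there is a
natural exact sequence
\[ \cR^0_7(Y)\to\cR^0_7(X_-)\oplus\cR^0_7(X_+)\to\cR^0_7(X)\to
   \cR^0_6(Y)\to\cdots. \]
\item[{\rm(3)}] For every $n$, the map $\EG\to pt$ induces isomorphisms
\[ \cR^{st}_n(\EG)\cong R^{st}_n(\Gamma)\qquad\text{and}\qquad
   \cR^0_n(\EG)\cong R_n(\Gamma). \]
\end{itemize}
The same holds for $\cP$ and $\Pos$, with the sequence in {\rm(2)} starting in
degree $6$.
\end{theorem}
The proof occupies the remaining sections.

\begin{remark}
If $M\times T^k$ admits a metric with $\scal>0$, then $[M]=0$ in
$R_n^{st}(\Gamma)$, as one sees on the covering $M\times\R^k$. The
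$S^1$-stability conjecture \cite{Ro} and the band width conjecture \cite{Gr}
suggest that stabilization loses nothing in high dimensions. We neither prove
nor use this.
\end{remark}

\begin{corollary}\label{ss}
There is a spectral sequence with $E^2$-term the Bredon homology
\[ H_p^\Gamma(\EG;\,\Gamma/H\mapsto R_q^{st}(H))\ \Longrightarrow\
   R^{st}_{p+q}(\Gamma), \]
in which only finite groups $H$ occur. In the spin case, and in the oriented
case, there is one generalized homology theory $h_*$ with
$R^{st}_*(\Gamma)\cong h_*(B\Gamma)$ for all torsion free $\Gamma$. In
particular, a homomorphism of torsion free groups which is an isomorphism on
integral homology is an isomorphism on $R^{st}_*$.
\end{corollary}
\begin{proof}
Filter the barycentric subdivision of $\EG$ by skeleta. If
$B=BSpin\times B\Gamma$ and $X$ is free, then $F$ identifies $\widetilde M$
with the pullback of $X\to X/\Gamma$. Hence $\cR^k_*(X)$ is the value on
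$X/\Gamma$ of the functor belonging to the trivial group. The same applies to
$BSO$.
\end{proof}

\begin{corollary}
Let $M^5$ be a closed connected spin manifold with torsion free acyclic
fundamental group, and let $g_0$ be a metric with $\scal>0$ on $M$. Then
$g\mapsto g_0\#g$ is a bijection from the concordance classes of such metrics
on $S^5$ to those on $M$.
\end{corollary}
\begin{proof}
Use $\cR^0_*$ for the trivial group. The suspension of $B\Gamma$ is
contractible, and it is a union of two cones. Its Mayer-Vietoris sequence
gives $\cR^0_6(B\Gamma)=\cR^0_6(pt)$. As in the previous proof, this says that
$R_6(1)\to R_6(\Gamma)$ is bijective. The map in question is equivariant for
the free transitive actions of these two groups \cite{St98}.
\end{proof}

\section{Scalar curvature of graphs}
\begin{convention}
A manifold with data on it is \emph{admissible} if it is closed, or if it is a
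compact manifold with a cylinder $N\times[0,\infty)$ attached, on which the
data converge with all derivatives to product data. Continuity of families
refers to uniform convergence of all derivatives.
\end{convention}

Let $\lambda(g)$ be the bottom of the spectrum of $-4\Delta+\scal$. We have
\begin{gather}
 P(g,\omega-\tfrac12Y^\flat)=P(g,\omega)+\delta Y-\tfrac14|Y|^2,\label{shift}\\
 \int 4|d\xi|^2+\scal\,\xi^2=\int P(g,\omega)\xi^2+|2d\xi-\xi\omega|^2.\notag
\end{gather}
So $P$ is concave in $\omega$, and $\lambda(g)\ge\inf P(g,\omega)$. Since
$P(g,d\log\xi^2)=\scal-4\Delta\xi/\xi$, the first eigenfunction gives equality
on a closed manifold. The next lemma is close to the conformal bordism theory
of \cite{AB}.

\begin{lemma}\label{weight}\
\begin{itemize}
\item[{\rm(1)}] Let $(M,g)$ have a product end with cross-section $N$. If
$\lambda(g)>\mu$ and $P(g_N,d\varphi_N)>\mu$, then $P(g,d\varphi)>\mu$ for some
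$\varphi$ which equals $\varphi_N$ far out.
\item[{\rm(2)}] $\cP^0_n(pt)=\Pos_n(\Gamma)$ and $\cR^0_n(pt)=R_n(\Gamma)$.
\end{itemize}
\end{lemma}
\begin{proof}
(1) Put $L=-4\Delta+\scal-\mu$, and take $\xi_0>0$ equal to $e^{\varphi_N/2}$
on the end. Choose $\chi\ge0$ with compact support such that $L\xi_0+\chi>0$.
The function $L^{-1}\chi$ is nonnegative and decays with all derivatives. Cut
it off far out and add it to $\xi_0$ to obtain $e^{\varphi/2}$.

(2) By scaling, each $\cP_n^{0,\eps}(pt)$ is the bordism group of pairs with
$P>0$. By (1) and concavity we may assume $\omega=d\varphi$ on cycles and
bordisms. There are no nonempty cycles for $n\le1$. If $(n-1)a+b=1$ and
$0\le b\le1/n$, then $e^{2a\varphi}g+e^{2b\varphi}dt^2$ has scalar curvature
\[ e^{-2a\varphi}\bigl(P(g,d\varphi)+((n-1)a^2+2ab-b^2)|d\varphi|^2\bigr)>0. \]
Send a cycle to $e^{2\varphi/(n-1)}g$. On a bordism use $e^{2\varphi/n}g$, and
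let $b$ decrease slowly from $1/n$ to $0$ along a long collar. This inverts
$g\mapsto(g,0)$. Indeed, $(g,d\varphi)$ is joined to its image by the pairs
$(e^{2a\varphi}g,\,b\,d\varphi)$ with $(n-1)a+b=1$ and $0\le b\le1$, for which
the same computation gives $P\ge e^{-2a\varphi}P(g,d\varphi)$.
\end{proof}

Consider a family of hypersurfaces $\Sigma$ in $(\bar M,\bar g,\bar\omega)$
with unit normal $\nu$, normal speed $\ell>0$ and second fundamental form $A$.
The Gauss equation and the variation formula for the mean curvature give
\begin{equation}\label{gauss}
 P(\bar g|_\Sigma,\bar\omega|_\Sigma+d\log\ell)=P(\bar g,\bar\omega)+|A|^2+
 |d\log\ell|_\Sigma^2+(\bar\delta\nu)^2+2\nu(\bar\delta\nu).
\end{equation}
Here $\bar\omega$ need not be closed. One only uses
$\dv\bar\omega=\dv_\Sigma\bar\omega|_\Sigma+\bar\omega(\nu)\operatorname{tr}A
+\nu(\bar\omega(\nu))+\langle\bar\omega|_\Sigma,d\log\ell\rangle$.

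Given $(g,\omega)$ and smooth functions $w$ and $\phi\ge0$, put
\begin{gather*}
 \kappa=\phi^2,\qquad W=\sqrt{1+\kappa|dw|^2},\qquad Z=\nabla w/W,\qquad q=|Z|,\\
 g'=g+\kappa\,dw^2,\qquad\omega'=\omega-d\log W.
\end{gather*}
Then $(g',\omega')$ has the same operator $\delta$ as $(g,\omega)$, and
\[ g'^{-1}=g^{-1}-\kappa Z\otimes Z,\quad|dw|_{g'}=q,\quad
   W^{-2}=1-\kappa q^2,\quad Zw=Wq^2. \]
Unmarked norms and derivatives refer to $g$. We also put
\[ \II=\nabla^2w/W,\quad\eta=\II(Z,\cdot),\quad
 h^2=\kappa|\II|_{g'}^2+\kappa^2|\eta|_{g'}^2,\quad e=q|d\phi|. \]

\begin{lemma}\label{graph}
With a universal constant in the error term,
\begin{align*}
 P(g',\omega')-P(g,\omega)={}&h^2+\kappa(\delta Z)^2+2Z(\kappa\,\delta Z)
 +2ZZ\kappa-\nabla^2\kappa(Z,Z)\\ &+O(\kappa q^2e(h+e)).
\end{align*}
Moreover $|ZZ\kappa-\nabla^2\kappa(Z,Z)|\le2e(h+e)$ and
$\phi|Z(q^2)|\le2q^2(h+\kappa q^2e)$.
\end{lemma}
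\begin{proof}
By continuity assume $\phi>0$. On $M\times\R$ take $\bar g=g+\kappa\,dt^2$ and
$\bar\omega=\omega-d\log\phi$. Then
$P(\bar g,\bar\omega)=P(g,\omega)-|d\log\phi|^2$. The vertical translates of
the graph of $w$ have $\ell=\phi/W$, $\bar\delta\nu=-\delta(\phi Z)$ and
\[ \pm A=\phi\,\II+d\phi\otimes Z^\flat+Z^\flat\otimes d\phi
   +\kappa(Z\phi)\,dw^2. \]
The left side of \eqref{gauss} is $P(g',\omega')$. From
$|\eta|_{g'}\le Wq|\II|_{g'}$ and $W^{-2}+\kappa q^2=1$ we get
$\phi|\eta|_{g'}\le qh$. So $\beta=\phi\langle\eta,d\phi\rangle_{g'}$ satisfies
$|\beta|\le eh$. Modulo the stated error,
\begin{align*}
 |A|^2&=\kappa|\II|_{g'}^2+4\beta+2e^2+2(Z\phi)^2,\\
 |d\log\ell|^2_{g'}-|d\log\phi|^2&=\kappa^2|\eta|_{g'}^2-2\beta-2e^2-(Z\phi)^2,\\
 (\bar\delta\nu)^2+2\nu(\bar\delta\nu)&=\kappa(\delta Z)^2+2Z(\kappa\,\delta Z)
 +ZZ\kappa-(Z\phi)^2.
\end{align*}
In the second line we used $d\log W=\kappa\eta+\kappa q^2d\log\phi$. This
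formula and $(\nabla_ZZ)^\flat=\eta-(Z\log W)Z^\flat$ also give
\[ ZZ\kappa=\nabla^2\kappa(Z,Z)+2\beta-2\kappa q^2(Z\phi)^2,\qquad
   Z(q^2)=2W^{-2}\eta(Z)-2\phi q^4Z\phi. \]
All three assertions follow.
\end{proof}

\begin{lemma}\label{pde}
On an admissible manifold let $\kappa=\tau r^4$, with $\tau>0$ constant and $r$
smooth. Let $H(x,w)$ be smooth with $\partial_wH\ge c>0$. Then
$\kappa\,\delta Z=H(x,w)$ has a unique admissible smooth solution $w$, and it
depends continuously on the data.
\end{lemma}
\begin{proof}
Let $M$ be closed, and first replace $r^2$ by $r^2+\eps$. In the metric
$\hat g=g/\kappa$ the equation reads
\[ \dv\hat Z+\hat\omega(\hat Z)=H(x,w),\qquad
   \hat Z=\hat\nabla w/(1+|dw|^2_{\hat g})^{1/2}, \]
with $\hat\omega=\omega+(\dim M-2)\,d\log\phi$. These data have bounded
geometry, uniformly in $\eps$. Large constants are barriers. Differentiating
the equation along $\hat\nabla w$ at a maximum of $|dw|_{\hat g}$ gives
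$c|dw|_{\hat g}^2\le C(1+|dw|_{\hat g})$. So the equation is uniformly
elliptic. The continuity method \cite{GT} gives a solution, with uniform
bounds on all $\hat g$-derivatives. Letting $\eps\to0$ we get a solution $w$
on $\{r\ne0\}$.

Define smooth functions on $M$ by $H(x,w_0)=0$ and
$H(x,w_{j+1})=\kappa\,\delta Z(w_j)$. Inductively
$w_{j+1}-w_j\in r^{2j+4}C^\infty(M)$. Thus $w-w_j$ solves a linear equation
which is uniformly elliptic for $\hat g$, with bounded coefficients, zero order
coefficient $\le-c$, and right side $O(r^{2j+4})$. The first two
$\hat g$-derivatives of $\log|r|$ are $O(r)$. Hence $Cr^{2j+4}+\eps r^{-2}$ is
a barrier where $r$ is small, and $w-w_j=O(r^{2j+4})$. Schauder estimates give
$\nabla^i(w-w_j)=O(r^{2j+4-2i})$. So $w$ extends smoothly by $w_0$.

Uniqueness follows from the maximum principle, and continuity from uniqueness
and the uniform bounds. If there is an end, close it up far out by doubling
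and pass to the limit. The translates of $w$ along the end subconverge to
bounded solutions on $N\times\R$. By the maximum principle the only such
solution is the one pulled back from $N$.
\end{proof}

The following application is a variant of the tangent prescription in
\cite{OA1,OA2}.

\begin{lemma}\label{one}
Let $(M,g,\omega,f)$ be admissible, with $|df|\le K$. There is a continuous
path $(g_L,\omega_L)$, $L\ge0$, starting at $(g,\omega)$, with
\[ g_L\ge g,\qquad P(g_L,\omega_L)\ge P(g,\omega)-16\pi^2K|df|_g. \]
For $L\ge1$ there is a continuous family of functions $f_L$ with $|f_L-f|<1/4$
and $|df_L|_{g_L}\le1/L$.
\end{lemma}
\begin{proof}
Put $\vartheta(x)=4\pi K\tan2\pi x$ and $L'=\max(1,L)$. With $\kappa=1$ solve
$\delta Z=\vartheta((w-Lf)/L')$. The functions $Lf+\text{const}$ are barriers
which keep the argument away from the poles, so Lemma \ref{pde} applies after
modifying $\vartheta$ there. Take $(g',\omega')$ and $f_L=w/L$. Since $Zw\ge0$
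and $2K\vartheta'=\vartheta^2+16\pi^2K^2$, Lemma \ref{graph} shows that $P$
changes by at least $\vartheta^2-2\vartheta'|df|\ge-16\pi^2K|df|$.
\end{proof}

\section{The Mayer-Vietoris sequence}\label{sec_mv}
\begin{convention}
In this section and the next we give the proofs for $\cP$. They apply to $\cR$
with degrees raised by one, since the interior of an $\cR$-cycle carries no
metric. Homotopies of $z$ and $F$ extend inward through a collar,
hypersurfaces extend by transversality, and maps to $\EG$ extend by the
universal property. In this section, constants $C$ depend only on $k$ and on
the complexes and maps between them.
\end{convention}

Maps and homotopies between cofinite complexes can be taken Lipschitz on
simplices. A homotopy of $z$ and $F$, or a compact path of pairs $(g,\omega)$,
gives a bordism when it is run slowly along a cylinder. So our groups are
$\Gamma$-homotopy functors. An equivariant map to $\Gamma/H$ is the same as a
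lift of the $B$-structure to $\widetilde B/H$. With Lemma \ref{weight} this
identifies the values on orbits.

Whenever $z$ is changed, we keep only the preimage of the open cube. In
particular we may replace $z$ by $4z$. After this only a compact domain $M'$
matters, with $|z|_\infty\ge2$ on its frontier. We double $M'$ along the
frontier, extend the covering and the maps by folding, and extend $(g,\omega)$
with $g$ so large that the Lipschitz bounds persist. To the boundary of a
bordism we attach a cylinder. The result is admissible. Our deformations
estimate $P$ pointwise, so its values outside $M'$ are irrelevant. In this way
they apply to cycles and bordisms.

\begin{proposition}\label{squeeze}
For cofinite $X$ and each $k$ there is $\eps_0>0$ such that for
$\eps\le\eps_0$ the map $\cP^k_n(X)\to\cP_n^{k,\eps}(X)$ is injective, and
every $\eps$-cycle is $C\eps$-bordant to the image of an element of
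$\cP_n^k(X)$.
\end{proposition}
\begin{proof}
Put $d=1+\dim X$. In the barycentric subdivision write $F=\sum_{j<d}f_jv_j$,
where $v_j$ is the barycenter of a $j$-simplex. Each $f_j$ is a function on
$M$, and $v_j$ is locally constant where $f_j>0$. Apply Lemma \ref{one}
successively to smoothings of the $2d\,f_j$ and to the coordinates of $z$.
This lowers $P$ by at most $C\eps^2$. It gives $z_L$, and functions $f_{j,L}$
within $1/(4d)$ of $f_j$. Let $F_L$ be the normalization of
$\sum_j(f_{j,L}-\frac1{2d})_+v_j$. Then $z_L$ and $F_L$ are $C/L$-Lipschitz, and
$F_L(x)$ lies in the simplex which carries $F(x)$.

The old maps stay controlled, because the metric increases. For $L\ge1/\eps$
the linear homotopy from the old maps to the new ones is $C\eps$-controlled.
Let $L\to\infty$ and multiply the metric by $1/(\eps L)$. We get a path of
cycles with control tending to $0$, hence the required element of $\cP^k_n(X)$.

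Now let an $\eps'$-cycle bound an $\eps_0$-bordism, where $\eps'\le\eps_0$.
Apply the construction to the bordism, with $L$ so large that shrinking the
metric makes it an $\eps'$-bordism. Make the data exactly cylindrical far out.
On the boundary we have enlarged the metric, moved the maps linearly, and
shrunk the metric. All this happens through $C\eps'$-cycles. So the original
cycle is $C\eps'$-null bordant. As $\eps'$ is arbitrary, injectivity follows.
\end{proof}

We can therefore compute with single cycles and bordisms of sufficiently small
control, and may lose constant factors.

For $X=X_-\cup_YX_+$ replace $X$ by $X_-\cup Y\times[-1,1]\cup X_+$. Let
$f:M\to[-1,1]$ be the composite of $F$ with the cylinder coordinate. We may
assume that $f$ is smooth where $|f|<9/10$. Call a cycle or bordism
\emph{split}, with \emph{section} $N$, if $\{|f|\le1/2\}$ is a Riemannian
product of $N$ with an interval on which $f$ is linear, while $\omega$, $z$ and
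the map to $Y$ are pulled back from $N$.

\begin{lemma}\label{cut}
The following hold after one stabilization. They hold without stabilization if
$k=0$ and the manifold to be cut has dimension $\le7$.
\begin{itemize}
\item[{\rm(1)}] Every cycle is bordant to a split one.
\item[{\rm(2)}] A bordism with $|f|=1$ on its boundary can be replaced by a
split one with the same boundary.
\item[{\rm(3)}] If a split cycle bounds, then its section bounds over $Y$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{With stabilization.} Let $y$ be the new coordinate. Compose $(f,y)$ with
an isotopy of the square, supported in the disc of radius $9/10$, which ends
with a rotation by a right angle on the disc of radius $3/4$. Call the result
$(f',y')$ and replace $y'$ by $2y'$. Then $\{|f'|\le1/2\}$ is the product
$\{|f|<1/2\}\times\{|y|\le1/2\}$, and $f'=y$ there. This proves (1) and (2). A
null bordism yields a null bordism of the section $\{|f|<1/2\}$. If the cycle
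was already split, this section is up to sign the stabilization of the old
one. This proves (3).

\emph{Without stabilization.} By Lemma \ref{weight}, after lengthening collars
and necks, we may take $\omega=d\varphi$ with $\varphi$ pulled back on them.
All integrals below carry the weight $e^\varphi$. Arrange that $\pm1/2$ are
regular values of $f$. Put $H=-2\pi\eps\tan\pi f$, so that $H^2-2|dH|\ge-1$.

We use weighted $\mu$-bubbles \cite{Gr,CL}. In dimension $\le7$, the functional
$|\partial\Omega|-\int_\Omega H$, taken relative to a reference domain, has a
minimizer with $\{f\le-1/2\}\subset\Omega\subset\{f<1/2\}$ whose boundary
$\Sigma$ is smooth and lies in $\{|f|<1/2\}$. It has weighted mean curvature
$H$. Stability and \eqref{gauss} give $\lambda(\Sigma)\ge1/\eps-1$.

Comparing $\Omega$ with $\Omega\setminus\{\psi>t\}$ and integrating over $t$
gives $\int_\Sigma\psi\le\int_\Omega(|d\psi|+H\psi)$ for $\psi\ge0$ supported in
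$\{f\ge0\}$. For $\psi=\max(-H,0)\,\xi^2$ this yields
\[ 2\int_\Sigma H\xi^2\ge-\int_\Omega(4|d\xi|^2+\xi^2). \]
The same holds on the complement, with $-H$. Now cut along $\Sigma$ and insert
$\Sigma\times[0,\ell]$. The two corners contribute $\pm2\int_\Sigma H\xi^2$ to
the form $\int4|d\xi|^2+P\xi^2$, which is therefore at least
$(1/\eps-1)\int\xi^2$. Mollify the metric and $\varphi$ in the normal direction
as in \cite{Mi}. This replaces the corner terms by approximate delta functions,
up to bounded terms in a thin layer. So $\lambda\ge1/\eps-2$, uniformly for
$\ell$ in any compact interval.

This is a path of metrics starting near $g$, and the maps stay controlled.
Lemma \ref{weight} provides weights, pulled back from $\Sigma$ in the middle of
the cylinder once $\ell$ is large. Move $f$ linearly to the function which is
$\min(f,-1/2)$ on the side of $\Omega$, is $\max(f,1/2)$ on the other side, and
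is linear on that middle part. This proves (1) and (2).

For (3), double the null bordism with a collar of length $T$ in between, and
take a minimizer $\Omega$ in the double. The barriers near $f=\pm1/2$ do not
depend on $T$. On each slice of the collar, the functional of $\Omega$ exceeds
that of $\{f<0\}$ by at least the integral of $|H|$ over their symmetric
difference. Comparison with a domain which equals $\{f<0\}$ on the collar shows
that this integral, taken over the whole collar, is bounded independently of
$T$. So on suitable longer and longer pieces of the collar, $\Sigma$ converges
to $N\times\R$. The convergence is smooth by the regularity theorem.

Make $\Sigma$ exactly a product on such a piece, cut it there, and attach an
infinite cylinder. A slowly varying partition of unity shows that the result
has $\lambda\ge1/\eps-2$. By Lemma \ref{weight} it gives a null bordism of $N$
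over $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, {\rm(1)} and {\rm(2)}]
It suffices to treat cofinite complexes. Define $\partial[M]=[N]$ for split
$M$. This is well defined and natural by parts (1) and (3) of Lemma \ref{cut}.
Consecutive maps in the Mayer-Vietoris sequence compose to zero.

If a cycle over $Y$ bounds over $X_-$ and over $X_+$, the two null bordisms
glue to a split cycle with this section. If cycles over $X_-$ and $X_+$ are
bordant over $X$, part (2) gives a cycle over $Y$ bordant to both.

Finally let $M=M_-\cup_NM_+$ be split, with $N=\partial V$ over $Y$. Take a
right-angled hexagon with product collars along its sides, scaled so that its
curvature is tiny. Glue the products of $M_-$, $M_+$ and $V$ with intervals to
three alternate sides of $N\times\text{hexagon}$. This is a bordism from $M$ to
$(M_-\cup-V)\sqcup(V\cup M_+)$, a sum of cycles which deform into $X_-$ and
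$X_+$.

So the sequence is exact. In the stable case define the group of a pair
$(X,A)$ as the cokernel of the split injection induced by $X\to X\cup_AX$. The
exact sequence of a pair and excision follow from the Mayer-Vietoris sequence.
\end{proof}

\section{Bijectivity of the assembly map}
Part (3) of Theorem \ref{main} rests on the following deformation.

\begin{proposition}\label{control}
Let $(M,g,\omega)$ be admissible, with a $\Gamma$-covering. There is a
continuous admissible path $(g_s,\omega_s)$, $s\ge0$, starting at $(g,\omega)$,
with
\[ g_s\ge g,\qquad P(g_s,\omega_s)\ge P(g,\omega)-1. \]
For large $s$ there is a continuous admissible family of equivariant maps
$F_s:\widetilde M\to\EG$ whose Lipschitz constants for $g_s$ tend to $0$. Over
each member of a finite trivializing cover of $M$, all $F_s$ take values in one
simplex.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, {\rm(3)}]
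We show that $\cP^k_n(\EG)\to\cP^k_n(pt)$ is bijective for each $k$. Represent
an element of the target by an $\eps$-cycle with small $\eps$. Apply
Proposition \ref{control}, and then Lemma \ref{one} with $L=s$ to the
coordinates of $z$. After rescaling we have a path of cycles over one cofinite
subcomplex, with control tending to $0$. It defines a preimage, by
Proposition \ref{squeeze} for the point.

Let $X\subset\EG$ be cofinite and let $x\in\cP_n^k(X)$ map to zero. Represent
$x$ by an $\eps$-cycle $M$, where $\eps$ is fixed and small for $X$. Let $V$ be
an $\eps$-null bordism over the point. Apply Proposition \ref{control} to $V$.
Extend the functions $f_j$ from the proof of Proposition \ref{squeeze} from the
end to $V$, using a slowly varying cutoff. Then apply Lemma \ref{one} with
$L=s$ to them and to $z$.

After rescaling, the cross-section of the end gives a path of cycles $M_s$ over
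$X$ with control tending to $0$. They are $C\eps$-bordant to $M$ over $X$, with
$C$ depending only on $X$ and $k$. So they represent $x$, by
Proposition \ref{squeeze}. The linear homotopy from their maps to the maps
$F_s$ stays in a cofinite $X'\subset\EG$ independent of $s$. Together with
$(V,F_s)$ it gives null bordisms over $X'$ with control tending to $0$. Hence
$x$ vanishes in $\cP^k_n(X')$.
\end{proof}

Over a trivializing set, an equivariant map $u:\widetilde M\to\ell^2(\Gamma)$
is a family of functions $u_i$, one for each sheet. Expressions which are
symmetric in the $u_i$ are functions on $M$. The next proposition will be
proved in Section \ref{sec_flow}.

\begin{proposition}\label{flow}
Let $(M,g,\omega)$ be as above and let $A\ge1$. There are $c,K>0$ such that for
every $\gamma>0$ the following exist.
\begin{itemize}
\item[{\rm(1)}] An admissible compact path of pairs starting at $(g,\omega)$,
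along which the metric is $\ge g$ and $\Pi:=P-P(g,\omega)+\frac12\ge0$.
\item[{\rm(2)}] An admissible equivariant map $\bar u$ with $\bar u_i\ge0$ and
uniformly convergent $\sum\bar u_i^2$, such that at the end of the path
\[ |d\bar u_i|\le\min(K,\gamma(1+\Pi)), \]
and such that $|\bar u|\le2$ and $\max_i\bar u_i\ge c$ wherever $\Pi<A$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{control}]
Choose $\rho_1,\dots,\rho_J:M\to[0,1]$, supported in trivializing sets, with
$\max_j\rho_j=1$. Put $K_0=1+3\max|d\rho_j|$ and $A=64\pi^2JK_0^2$. We continue
the path of Proposition \ref{flow}.

Let $\bar u_1^*\ge\bar u_2^*\ge\cdots$ be the ordered coordinates. Fix
$N\ge16/c^2$ and put $d_l=\bar u_l^*-\bar u_{l+1}^*$ for $l\le N$. These are
Lipschitz functions on $M$ with $|dd_l|\le2\sup_i|d\bar u_i|$. Where $\Pi<A$,
one of them is at least $c/(2N)$.

Apply Lemma \ref{one} successively to smoothings of the $8Nd_l/c$. We get
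$1/L$-Lipschitz functions $w_l$ within $1/2$ of $8Nd_l/c$. The loss in $P$ is at
most $C(c,K)\gamma(1+\Pi)$. We choose $\gamma$ so that this is at most
$(1+\Pi)/4$.

Let $\chi:\R\to[0,1]$ be smooth, $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$.
Put $\beta=\prod_{l\le N}(1-\chi(w_l-1))$. Then $\beta=0$ where $\Pi<A$, and
$|d\beta|\le1/3$ for $L\ge L_0$. For such $L$ apply Lemma \ref{one}, with
parameter $L-L_0$, to the functions $3\rho_j\beta$. Call the results
$w_{N+j}$. The loss is at most $16\pi^2JK_0^2=A/4$, and it occurs only where
$\Pi\ge A$. Altogether $P\ge P(g,\omega)-1$.

At each point some $w_l$ with $l\le N+J$ is at least $2$. If $l\le N$ and
$w_l\ge1$, then $d_l\ge c/(16N)$. There the $l$ largest coordinates of $\bar u$
form a locally constant subset of $\Gamma$, whose barycenter we call $v_l$. If
$w_{N+j}\ge1$, then $\rho_j>0$, and the trivialization provides a vertex
$v_{N+j}$. The map
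\[ F=\sum_l\chi(w_l)v_l\Big/\sum_l\chi(w_l) \]
is equivariant, with Lipschitz constant $O(1/L)$. Apart from the $v_{N+j}$ it
involves only coordinates with $\bar u_i\ge c/(16N)$. Locally these form a
finite set independent of $L$.
\end{proof}

\section{Simultaneous deformation along all sheets}\label{sec_flow}
It remains to prove Proposition \ref{flow}. Let $m=\dim M$, and write $g_0$
and $P_0$ for the initial metric and curvature. We let a map $u$ relax, stretch
the metric by $\sum du_i^2$, and keep track of $P$ minus an energy of $u$, as in
List's flow \cite{Li}. The sheets can be ordered only locally, so this is done
in small local steps.

Choose $r_1,\dots,r_J\ge0$, supported in trivializing sets, with
$\sum r_j^4=1$. Fix a positive summable function on $\Gamma$. Read it in each
trivialization, add the results with weights $r_j$, and normalize. This gives
the initial map $u^0$, with $u_i^0>0$ and $|u^0|=1$. Only finitely many
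coordinates will be changed, so all series below converge uniformly. Write
$E=\sum_i|du_i|^2$, for the current map and metric.

Let $\Phi\ge0$ be smooth and convex, with $\Phi(1)=0$, $\Phi\ge A$ outside
$[1/2,2]$, and $\Phi''=0$ on $[3,\infty)$. We use parameters $\alpha_0\le1$ and
$\eps\le\alpha_0/4$, and put
\[ \alpha(t)=\alpha_0\sqrt{1+t},\qquad\sigma=\eps^2,\qquad\theta=(1-\eps)^2. \]
Choose an even smooth $\psi:\R\to[0,2A]$, supported in $[-\eps,\eps]$, with
$|x\psi'(x)|\le\eps$ and with $\psi=2A$ on an interval $[-2c,2c]$. This defines
$c$. Put
\[ \cB(u)=\Phi(|u|^2)+\sum_i\int_0^{u_i}2x\psi(x)\,dx. \]
Then $\cB(u^0)\to0$ uniformly as $\eps\to0$, and
\begin{equation}\label{pot}
 \cB(u)<A\quad\Longrightarrow\quad|u|^2\le2\ \text{ and }\ \max_iu_i>2c.
\end{equation}
Lemma \ref{step} below involves a constant $C_1$ which depends only on $A$,
$\Phi$, $g_0$ and the $r_j$. We fix $\alpha_0$, and then $\eps$, so that
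\begin{equation}\label{budget}
 \alpha_0E(u^0)+\cB(u^0)+m\alpha_0+4m(JC_1\eps)^2\alpha_0^{-3}\le\tfrac14.
\end{equation}

Next fix an integer time $T$, and let $1/\tau$ be a large integer. From now on,
constants $C$ and terms $o(1)$, as $\tau\to0$, may depend on all previous
choices. They do not depend on the point or on the number of steps performed.

Let $\zeta$ be a nonincreasing cutoff, with $\zeta(x)=1$ for $x\le\tau^{-1/3}$
and $\zeta(x)=0$ for $x\ge\tau^{-2/5}$. We take a fixed function of
$\log x/\log\tau$, so that $|x\zeta'|\le o(1)\sqrt\zeta$. Put
\[ a=\sigma+(\alpha-\sigma)\zeta,\qquad\Psi(x)=\int_0^x2y\,a(y)\,dy,\qquad
   U=P-\sum_i\Psi(|du_i|)-\cB(u). \]

\begin{definition}
A \emph{step} depends on $r=r_j$ and on a sheet $i$ over its support. Put
$\kappa=\tau r^4$. Let $u^+$ arise from $u$ by replacing $u_i$ with the solution
$w=u_i+v$ of
\[ \kappa(\delta Z-f)=\sigma v,\qquad
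 f=\frac{\partial_i\cB(u^+)}{2\alpha-\sigma}
  =\frac{2w\,(\Phi'(|u^+|^2)+\psi(w))}{2\alpha-\sigma}. \]
The new pair is $(g',\,\omega'-\frac12g'(Y,\cdot))$, where
\begin{equation}\label{Y}
 Y=\zeta(q)\,yZ,\qquad
 y=2(\alpha-\sigma)v-2Z\kappa-\kappa f-\theta\kappa q^2/w.
\end{equation}
A \emph{block} consists of one step for each $i$ in a finite set $I$, with $j$
fixed. We choose $I$ so that $\sum_{i\notin I}(u_i^2+|du_i|^2)\le\tau$ on the
support of $r_j$. A \emph{round} consists of one block for each $j$. We perform
rounds at the times $t=0,\tau,\dots,T-\tau$, with $\alpha=\alpha(t)$.
\end{definition}

Since $\partial_i^2\cB$ is bounded, Lemma \ref{pde} applies for small $\tau$.
The maximum principle preserves $0<u_i\le1$, because $f=0$ at $w=0$ and $f\ge0$
for $w\ge1$. Nothing changes at points where $r=0$. Replacing $r$ by $sr$ with
$0\le s\le1$ turns each step into a path. We allow the last step performed to
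be such a partial step, and count it as a separate block.

For a step put $b=\sigma v/\phi$ and $p=\phi q^2/w$, evaluate $a$ and $\zeta$ at
$q$, and define
\begin{gather*}
 D=2(W-1)q^2+\kappa\sum_{l\ne i}(Zu_l)^2\ \ge\ \kappa q^4,\\
 \cG=\frac\eps8(h^2+\zeta p^2)+\frac a{2\sigma}b^2+
     \frac\sigma4\bigl(|Z-\nabla u_i|^2+D\bigr).
\end{gather*}
We call $\cG$ the \emph{gain}. It is zero where $r=0$. The step is \emph{tame}
at a point if $q$ and all $|du_l|$ are less than $\tau^{-1/3}$ there.

\begin{lemma}\label{step}
For small $\tau$, the change of $U$ in a step is at least
\begin{equation}\label{rough}
 \cG-C\bigl(|\nabla^2\kappa(Z,Z)|+\tau q^2+\tau wq+
 \tau w^21_{\{|u^+|^2\le3\}}\bigr).
\end{equation}
Where the step is tame, it is at least
\begin{equation}\label{fine}
\begin{split}
 \cG&+\frac\alpha2D-\frac{C_1\eps}\alpha\tau q^2
 +\frac{2\kappa\Phi''}{2\alpha-\sigma}\,w\,Z|u^+|^2\\
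 &-\nabla^2\kappa(Z,Z)-(f+\theta q^2/w)Z\kappa.
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
Put $\Lambda=\alpha/\sigma-1\ge\alpha/(2\eps^2)\ge2/\eps$. Insert
$\delta Z=f+b/\phi$ in Lemma \ref{graph} and \eqref{shift}. The change of $P$
is the sum of
\begin{align*}
 Q_0&=y\,Z\zeta-\tfrac14|Y|_{g'}^2+O(\kappa q^2e(h+e)),\\
 Q_1&=h^2+(1+2\Lambda\zeta)b^2+
   \zeta\bigl(\theta Wp^2-\theta\kappa Z(q^2)/w-\theta pb-4b\,Z\phi\bigr),\\
 Q_2&=2a\,Zv+(2+(2\Lambda-1)\zeta)\sigma vf+(1-\zeta)\kappa f^2,\\
 Q_3&=(2-\zeta)\kappa\,Zf-\theta\zeta\kappa q^2f/w,\\
 Q_4&=2(1-\zeta)ZZ\kappa-\nabla^2\kappa(Z,Z)+
   \bigl((2-3\zeta)f-\theta\zeta q^2/w\bigr)Z\kappa.
\end{align*}
Call a term \emph{negligible} if it is bounded by $o(1)(\cG+\tau q^2)$. Since
$g\ge g_0$, we have $e^2\le4\tau q^2|dr|_{g_0}^2$ and
$\kappa q^2e\le C\sqrt{\tau D}$.

The term $Q_0$ is negligible. Indeed, $|y|\le C\phi(|b|+e+\phi+p)$ and
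$\phi|Z\zeta|\le o(1)\sqrt\zeta(h+e)$. Also $q\ge1$ where $\zeta'\ne0$, and
$\kappa q^2\le\tau^{1/5}$ where $\zeta\ne0$.

In $Q_1$ use $\kappa|Z(q^2)|/w\le2p(h+\kappa q^2e)$ and
\[ 2\theta ph\le(1-\eps)(h^2+\theta p^2),\quad
   p|b|\le\tfrac\eps4p^2+\tfrac1\eps b^2,\quad
   4|b|e\le\tfrac\Lambda2b^2+\tfrac8\Lambda e^2. \]
As $\theta\ge1/2$, we get up to a negligible term
\[ Q_1\ge\eps h^2+\tfrac\eps4\zeta p^2+\tfrac a\sigma b^2-16\eps^2e^2/\alpha. \]

The term $Q_2$ pays for the change of the energy and of $\cB$. The function
$\xi\mapsto\Psi(|\xi|)$ has Hessian $\ge\sigma$, so
\[ 2a\,Zv\ge\Psi(q)-\Psi(|du_i|)+\tfrac\sigma2|Z-\nabla u_i|^2+2a(W-1)q^2. \]
For $l\ne i$, the new metric lowers $\Psi(|du_l|)$ by at least
$a(|du_l|)\kappa(Zu_l)^2$. Thus $2a\,Zv$ exceeds the change of $\sum\Psi$ by
$\frac\sigma2|Z-\nabla u_i|^2+\sigma D$. In the tame case $\sigma D$ improves to
$\alpha D$. The change of $\cB$ is at most $(2\alpha-\sigma)vf+Cv^2$, and $v^2$
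is negligible. The other two summands of $Q_2$ add up to $(2\alpha-\sigma)vf$ if
$\zeta=1$. Otherwise $q\ge1$, and they differ from it by
$O(\phi q|b|+\kappa q^2)$.

Using $Zw=Wq^2$ we find, up to $O(\tau D)$,
\[ Q_3=(2-\zeta-\theta\zeta)\kappa q^2\frac fw+
 \frac{2(2-\zeta)\kappa}{2\alpha-\sigma}
 \bigl(w\psi'(w)q^2+\Phi''w\,Z|u^+|^2\bigr). \]
If $\zeta=1$, the coefficient of $\kappa q^2$ is $O(\eps/\alpha)$, with a
constant depending only on $A$ and $\Phi$. The positive terms found above add
up to at least $2\cG$, and to at least $2\cG+\alpha D/2$ in the tame case. This
proves \eqref{fine}.

For \eqref{rough} apply Young's inequality to the bounds
\begin{align*}
 \phi\,\bigl|\Phi''Z|u^+|^2\bigr|&\le C(\phi Wq^2+\sqrt D)\,1_{\{|u^+|^2\le3\}},\\
 |Q_4|&\le3|\nabla^2\kappa(Z,Z)|+Ce(h+e+\sqrt\zeta\,p+\phi w).\qedhere
\end{align*}
\end{proof}

All remaining estimates take place at one fixed point of $M$. Let $G$ be the
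sum of the gains of the steps performed, and $G_t$ the sum over the round at
time $t$. Let $E_t$ be the largest value of $E$ in that round, and put
$S=\tau\sum_{\text{steps}}q^2$.

\begin{lemma}\label{energy}
Let $\cD$ be the sum of $D$ over a block, and let $E'$ be the value of
$\sum_{i\in I}|du_i|^2$ after it. Then $\kappa E'^2\le2m\cD$. Moreover
\begin{gather*}
 E_t\le C\bigl(1+\sqrt{(G_{t-\tau}+G_t)/\tau}+G_{t-\tau}+G_t\bigr),\\
 S+\tau\sum_tE_t\le C(1+\sqrt G+\tau G),
\end{gather*}
and the total variation of $u$ from block to block is at most $C\sqrt G$.
\end{lemma}
\begin{proof}
The formula for $g'^{-1}$ gives $\sum(2W-1)q^2\le E'+\cD$, with the sum over the
block. Also $\log W^2\le2(W-1)\le\kappa q^2(2W-1)$. So the increase $\ell$ of
$\log\det g$ satisfies
\begin{equation}\label{logdet}
 \ell\le\kappa(E'+\cD).
\end{equation}
The increase of the metric has eigenvalues $\mu_1,\dots,\mu_m$ with respect to
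the new metric, and their sum is $\kappa E'$. Hence
$\ell=-\sum\log(1-\mu_j)\ge\kappa E'+(\kappa E')^2/(2m)$. This proves the first
claim.

Each complete round has a block with $\kappa\ge\tau/J$ at our point. After it,
$E\le\tau+C\sqrt{G_t/\tau}$. During any block $\sqrt E$ grows by at most
$(\sum|Z-\nabla u_i|^2)^{1/2}\le C\sqrt{G_t}$. This bounds $E_t$. Over a block
we have $\sum q^2\le E'+\cD$ and $\sum v^2\le C\tau G_t$. The other claims follow
by the Cauchy-Schwarz inequality, as there are $T/\tau$ rounds.
\end{proof}

\begin{lemma}\label{hess}
$\sum_{\text{steps}}|\nabla^2\kappa(Z,Z)|\le C\bigl(S+\sqrt{(1+G)S}\bigr)$.
\end{lemma}
\begin{proof}
Number the steps, and let $g_\mu$ be the metric after step $\mu$. The formulas
for $g'$ and $g'^{-1}$ give
\begin{equation}\label{tele}
 \sum_{\nu>\mu}\kappa_\nu Z_\nu\otimes Z_\nu\le g_\mu^{-1},\qquad
 \sum_{\mu<\nu}\kappa_\mu\,dw_\mu^2\le g_{\nu-1}.
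\end{equation}
Let $\varrho$ be one of $r_1,\dots,r_J$. By the formula for the Christoffel
symbols, step $\mu$ changes $\nabla^2\varrho$ by
\begin{equation}\label{christ}
 T_\mu+\tfrac12\langle d\varrho,d\kappa\rangle_{g'}\,dw^2,\qquad
 T_\mu=-(Z\varrho)\bigl(\kappa\II+
 \tfrac12(d\kappa\otimes Z^\flat+Z^\flat\otimes d\kappa)\bigr).
\end{equation}
We have $|T_\mu|_{g_\mu}\le\phi|Z\varrho|(h+2e)$. Put
$T_0=\nabla^2_{g_0}\varrho$. Then \eqref{tele} gives
$\sum|T_\mu|_{g_\mu}\le C\sqrt{1+G+S}$.

Now $|\nabla^2\kappa(Z,Z)|\le4\tau r^3|\nabla^2r(Z,Z)|+C\tau q^2$. Write
$r_{(\nu)}$ for the cutoff used in step $\nu$. By \eqref{tele} and
$|Z_\nu|_{g_\mu}\le q_\nu$,
\[ \sum_{\nu>\mu}\tau r_{(\nu)}^3|Z_\nu|_{g_\mu}^2\le\sqrt{mS}. \]
So the tensors $T_\mu$ contribute at most $C\sqrt{(1+G+S)S}$. The other terms of
\eqref{christ} contribute at most
\[ C\sum_{\mu<\nu}\tau^2r_{(\mu)}^3r_{(\nu)}^3(Z_\nu w_\mu)^2\le
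   C\tau\sum_{\mu<\nu}(\kappa_\mu+\kappa_\nu)(Z_\nu w_\mu)^2\le CS, \]
where the last step uses both parts of \eqref{tele}.
\end{proof}

\begin{lemma}\label{sum}
For small $\tau$ we have $U\ge P_0-\frac12+\frac12G$ throughout the process. For
any fixed $G_*$ and small $\tau$, all steps are tame at points where $G\le G_*$.
\end{lemma}
\begin{proof}
Changing $\alpha$ after a round lowers $U$ by at most $\tau\dot\alpha(t)E$. Over
a block, the sum of $w^21_{\{|u^+|^2\le3\}}$ is at most $3$, and the sum of
$w^2$ is at most $C(1+G)$. So \eqref{rough} and the last two lemmas show that the
total change of $U$ is at least
\[ G-C(1+G^{3/4}+\sqrt\tau\,G). \]
For a suitable $G_*$ independent of $\tau$, this exceeds $G/2$ when $G\ge G_*$.
With \eqref{budget} this settles such points.

Let $G\le G_*$. By Lemma \ref{energy}, $E$ and $q^2$ are at most $C\tau^{-1/2}$,
so all steps are tame. Also $S+\tau\sum E_t\le C$. By \eqref{logdet} all metrics
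are uniformly equivalent at our point. By \eqref{logdet}, \eqref{christ} and
Lemma \ref{energy}, the oscillations of $g$, $\nabla^2r_j$ and $u$ over the
rounds have bounded sum. An incomplete last round costs $O(\sqrt\tau)$ by
\eqref{rough}.

We sum \eqref{fine} over the complete rounds. Put
$\mu=\dot\alpha+JC_1\eps/\alpha$. For each block Lemma \ref{energy} gives
\[ \frac\alpha2\cD\ge\frac\alpha{4m}\kappa E'^2\ge
   \kappa\Bigl(\mu E'-\frac{m\mu^2}\alpha\Bigr). \]
After inserting this, we \emph{freeze} every term except $\cG$. That is, we
replace $g$, $\nabla^2r_j$, $u^+$, $w$ and $Z$ by the values of $g$,
$\nabla^2r_j$, $u$, $u_i$ and $\nabla u_i$ at the beginning of the round, and sum
over all sheets. We claim that this causes a total error $o(1)$.

Within a round, the families $(Z^\flat)_{i\in I}$ and $(du_i)_i$ stay within
$\Delta_t=C(\sqrt{G_t}+\sqrt\tau)$ of the initial $(du_i)_i$ in $\ell^2$. This
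follows from $|Z^\flat-du_i|^2+|dw-Z^\flat|^2\le C\cG$ and the choice of $I$.
Apart from $(q^2/w)Z\kappa$, all terms are at most quadratic in these families
and have a factor $\tau$. Their total error is therefore at most
\[ C\tau\sum_t\bigl(\sqrt{1+E_t}\,\Delta_t+\Delta_t^2\bigr)
   +C\tau(1+\max_tE_t)=O(\sqrt\tau). \]

The same bound holds for $\min(q/w,R)\,q\,Z\kappa$, for each fixed $R$. Indeed
this expression is homogeneous of degree two in $(w,Z)$ and Lipschitz on
bounded sets. It differs from $(q^2/w)Z\kappa$ by at most $C\tau r^3q^3/w$, and
only where $q\ge Rw$. There
\[ \tau r^3q^3/w\le\begin{cases}R^{-1/2}p^2&\text{if }r\ge R^{-1/2},\\
   R^{-1/2}\sqrt\tau\,pq&\text{if }r\le R^{-1/2}.\end{cases} \]
These terms sum to at most $CR^{-1/2}$. The frozen truncated terms cancel, as we
see next. So we freeze only them, and let $R\to\infty$ after $\tau\to0$. This
proves the claim.

In a frozen round the functions $\kappa$ add up to the constant $\tau$. Hence
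the terms containing $d\kappa$ or $\nabla^2\kappa$ cancel. The terms linear in
$E$, including the cost of changing $\alpha$, cancel by the definition of $\mu$.
The terms with $\Phi''$ add up to
$\tau\Phi''\,\bigl|d|u|^2\bigr|^2/(2\alpha-\sigma)\ge0$. The total change of $U$
is thus at least
\[ G-m\int_0^\infty\frac{\mu^2}\alpha\,dt-o(1)\ \ge\
   G-m\alpha_0-4m(JC_1\eps)^2\alpha_0^{-3}-o(1). \]
Now apply \eqref{budget}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{flow}]
Lemma \ref{sum} gives $\Pi\ge\cB(u)+G/2$ along the whole path. This proves (1).
For (2) put $K=2+\sum_j\max|d(r_j^4)|_{g_0}$ and choose an integer
$t_1\ge4/\gamma^2$. Take $T>t_1$ so large that
$4At_1\le c^2\sigma\alpha(T-t_1)$. Define
\[ \bar u=\frac1{t_1}\sum\kappa\,u. \]
The sum runs over the blocks of the last $t_1/\tau$ rounds, and $u$ is the map
after the block. The weights $\kappa/t_1$ add up to one.

The final metric dominates $\sum\kappa\,du_i^2$, summed over those blocks in
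which $i\in I$. In the other blocks $|du_i|^2\le\tau$. So
$t_1^{-1}\sum\kappa\,du_i$ has norm at most $t_1^{-1/2}+\sqrt\tau$. The remaining
part of $d\bar u_i$ is $t_1^{-1}\sum u_i\,d\kappa$, which has norm at most $K-2$.
Its norm is also at most $C\tau\sqrt G$, by Lemma \ref{energy} and because the
$d\kappa$ of a round add up to zero. Hence $|d\bar u_i|\le K$ everywhere. For
small $\tau$ we have $|d\bar u_i|\le\gamma$ where $G\le2K/\gamma$, and elsewhere
$K\le\gamma\Pi$.

Finally let $\Pi<A$ at a point. Then $G<2A$, all steps are tame, and
$v^2\le2\kappa\cG/(\alpha\sigma)$ in each step. By the Cauchy-Schwarz inequality,
every $u$ in the average differs from the final one by at most
\[ \bigl(2t_1G/(\sigma\alpha(T-t_1))\bigr)^{1/2}\le c. \]
The final $u$ has $\cB(u)<A$. So \eqref{pot} gives $|\bar u|\le2$ and
$\max_i\bar u_i\ge c$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AB} K.~Akutagawa, B.~Botvinnik, Manifolds of positive scalar curvature
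and conformal cobordism theory, Math.\ Ann.\ 324 (2002).
\bibitem{CL} O.~Chodosh, C.~Li, Generalized soap bubbles and the topology of
manifolds with positive scalar curvature, Ann.\ of Math.\ 199 (2024).
\bibitem{DL} J.~F.~Davis, W.~L\"uck, Spaces over a category and assembly maps in
isomorphism conjectures in $K$- and $L$-theory, $K$-Theory 15 (1998).
\bibitem{FJ} F.~T.~Farrell, L.~E.~Jones, Isomorphism conjectures in algebraic
$K$-theory, J.\ Amer.\ Math.\ Soc.\ 6 (1993).
\bibitem{GT} D.~Gilbarg, N.~Trudinger, Elliptic partial differential equations
of second order, Springer, 1983.
\bibitem{Gr} M.~Gromov, Four lectures on scalar curvature, arXiv:1908.10612.
\bibitem{JS} M.~Joachim, T.~Schick, Positive and negative results concerning the
Gromov-Lawson-Rosenberg conjecture, arXiv:math/9903007.
\bibitem{Li} B.~List, Evolution of an extended Ricci flow system, Comm.\ Anal.\
Geom.\ 16 (2008).
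\bibitem{MWXYZ} Q.~Ma, J.~Wang, Z.~Xie, G.~Yu, B.~Zhu, Positive scalar curvature
and higher $\widehat A$-genera, arXiv:2612.11678.
\bibitem{Mi} P.~Miao, Positive mass theorem on manifolds admitting corners along
a hypersurface, Adv.\ Theor.\ Math.\ Phys.\ 6 (2002).
\bibitem{OA1} OpenAI, Positive scalar curvature forces rational inessentiality,
preprint, 2026, github.com/openai/math.
\bibitem{OA2} OpenAI, An integral scalar curvature bound for real simplicial
volume, preprint, 2026, github.com/openai/math.
\bibitem{OA3} OpenAI, A torsion-free counterexample to reduced Baum--Connes
injectivity; An irrational-trace counterexample to reduced Baum--Connes,
preprints, 2026, github.com/openai/math.
\bibitem{Pe} G.~Perelman, The entropy formula for the Ricci flow and its
geometric applications, arXiv:math/0211159.
\bibitem{Qu} F.~Quinn, Ends of maps II, Invent.\ Math.\ 68 (1982).
\bibitem{Ra} A.~Ranicki, Lower $K$- and $L$-theory, Cambridge Univ.\ Press, 1992.
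\bibitem{Ro} J.~Rosenberg, Manifolds of positive scalar curvature: a progress
report, Surveys in Differential Geometry XI (2007).
\bibitem{Sch} T.~Schick, A counterexample to the (unstable)
Gromov-Lawson-Rosenberg conjecture, Topology 37 (1998).
\bibitem{SY} R.~Schoen, S.-T.~Yau, Proof of the positive mass theorem II, Comm.\
Math.\ Phys.\ 79 (1981).
\bibitem{St98} S.~Stolz, Concordance classes of positive scalar curvature
metrics, preprint, Notre Dame, 1998.
\bibitem{St22} S.~Stolz, Positive scalar curvature -- constructions and
obstructions, arXiv:2202.05904.
\end{thebibliography}
\end{document}
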